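\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\WW}{{\cal W}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\TT}{{\sf T}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fract}{\operatorname{Fract}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\begin{document}
\title{Prime spectrum of double affine Hecke algebras and quantized Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Introduction.}
Duflo's theorem [D] says that every primitive ideal in the enveloping algebra of a semisimple Lie algebra is the annihilator of a simple highest weight module. In particular, each central character carries only finitely many primitive ideals. Similar results were proved by Musson and Van den Bergh for torus invariants in rings of differential operators [MV], and by Ginzburg for rational Cherednik algebras [G]. Losev described the primitive ideals of symplectic reflection algebras in terms of finite dimensional modules over the algebras of parabolic subgroups [L1]. He also proved that the prime spectrum is finite for filtered quantizations with finitely many symplectic leaves [L2].

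The same questions arise for Cherednik's double affine Hecke algebra at a numerical value of $q$, and for quantized $K$-theoretic Coulomb branches. The arguments of [G], [L1], [L2] use the Poisson geometry of an associated graded algebra and do not apply here. Simple weight modules have been studied in detail, see [V], [W]. But, as far as I know, it has remained open whether these algebras have finitely many primitive ideals, and whether weight modules detect all of them.

This paper answers both questions affirmatively for every $q$ that is not a root of unity and for all values of the other parameters (Theorem 3.1, Corollary 3.2). For $K$-theoretic Coulomb branches the derived subgroup of the gauge group is assumed simply connected, as it is in all quiver gauge theories. For the double affine Hecke algebra of any root system, including the type $C^\vee C_n$, we obtain a bijection between prime ideals and classes of finite dimensional simple modules over parabolic double affine Hecke algebras (Theorem 3.7). A criterion of simplicity follows (Corollary 3.8). As in [L1], the finite dimensional modules themselves are not listed. We also show that prime factors satisfy the quantum Gelfand--Kirillov conjecture up to Morita equivalence and a finite extension (Theorem 3.4).

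The proofs rest on two conditions, G1 and G2. The first defines the Galois orders of Futorny and Ovsienko [FO]. The local description of weight modules in Lemmas 2.1 and 2.2 goes back to [DFO], [FO], [W], and the division of weights into finitely many regions to [MV], [W]. Lemma 3.6 is a version of Lusztig's reduction by intertwiners [Lu]. Its proof uses the fact that elements with locally finite adjoint action give denominator sets, which Panov applied to prime factors of quantum solvable algebras [P].

\section{Main definitions and examples}

The ground field is $\C$. Let $Y$ be a lattice with dual $Y^*$, let $P\subset Y$ be a sublattice of finite index, and let $W$ be a finite group of automorphisms of $Y$ preserving $P$. We treat two cases together.

In the {\it multiplicative case} $T=Y\otimes\C^*$, and $q\in\C^*$ is not a root of unity. An element $\mu\in P$ acts on $T$ as the translation by $\mu(q)$. In the {\it additive case} $T=Y\otimes\C$, the element $\mu$ acts as the usual translation, and $q^\Z$ should be read as $\Z$. In both cases we write the group law of $T$ additively and denote the translation by $t_\mu:x\mapsto x+\mu$. A character $\chi\in Y^*$ is a function on $T$, and
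$$\chi(x+\mu)=\chi(x)\iff\langle\chi,\mu\rangle=0 .$$

Put $\WW=W\ltimes P$, $\La=\C[T]$ and $K=\C(T)$. In the skew group ring $K*\WW$ we have $wf=w(f)w$, where $w(f)(x)=f(w^{-1}x)$. The stabilizer $\WW_x$ of any point $x\in T$ is finite. For a subspace $I\subset K*\WW$ and a subset $S\subset\WW$ we put
$$I[S]=I\cap\bigoplus_{w\in S}Kw .$$

\st{Definition 1.1.} A {\it wall} is a hypersurface with an equation $\chi-c=0$, where $0\ne\chi\in Y^*$ and $c$ is a constant. An {\it arrangement} is a union of finitely many $\WW$-orbits of walls.

\medskip
We fix an arrangement, and from now on a wall means one of its members. Let $A$ be an algebra with $\La\subset A\subset K*\WW$.

\st{Condition G1.} For every finite $S\subset\WW$ the left $\La$-module $A[S]$ is finitely generated.

\medskip
Such a module has bounded denominators, so it is finitely generated on the right too.

\st{Condition G2.} For every $\mu\in P$ the algebra $A$ contains an element $u_\mu=f_\mu t_\mu$, where $f_\mu$ is a product of equations $\chi-c$ of walls with $\langle\chi,\mu\rangle\ne0$.

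\st{Definition 1.2.} For $x\in T$, intersect the fixed locus of $\WW_x$ with all walls through $x$. Let $Z(x)$ be the connected component of this intersection that contains $x$. The varieties $Z(x)$ are called {\it flats}. For a flat $Z$ we put
$$Z^\circ=\{x: Z(x)=Z\},\qquad P_Z=\{\mu\in P: Z+\mu=Z\},$$
and we denote by $G_Z$ the pointwise stabilizer of $Z$ in $\WW$.

\medskip
By definition, every flat through $x$ contains $Z(x)$. If $x\in Z^\circ$, then $\WW_x=G_Z$, and every wall through $x$ contains $Z$. The set $Z^\circ$ is $P_Z$-stable.

\st{Lemma 1.3.} Every $P_Z$-orbit in a flat $Z$ is Zariski dense in $Z$. There are finitely many $P$-orbits of flats.

\st{Proof.} The condition $wx+\nu=x$, with $w\in W$ and $\nu\in P$, means that $\chi(wx+\nu)=\chi(x)$ for all $\chi$ in a fixed basis of $Y^*$. Hence a flat is a component of a set $\{\chi_1=c_1,\ldots,\chi_r=c_r\}$. Here the $\chi_i$ are linearly independent and belong to a fixed finite set, and the $c_i$ belong to a fixed finite union of cosets of $q^\Z$.

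The image of $(\chi_1,\ldots,\chi_r):P\to\Z^r$ has finite index, which gives the second statement. The kernel of this map is $P_Z$. It has rank $\dim Z$, and its orbits are dense because $q^\Z$ is infinite. $\Box$

\st{Example 1. Double affine Hecke algebras.}
We use the basic representation ([C], Chapter 3; [M], Chapter 4). Let $R$ be a reduced affine root system consisting of functions $a=\alpha+k$ on $Y\otimes\mathbb R$, with $\alpha\in Y^*$ and $k\in\Z$. Let $W$ be its finite Weyl group and $\WW$ an extended affine Weyl group. The fractional powers of $q$ in [C], [M] are removed by replacing $q$ with a root of it. Put $e^a=q^k\alpha\in\La$.

Choose $\WW$-invariant parameters $\tau_a,\tau'_a\in\C^*$, with $\tau'_a=\tau_a$ unless $\alpha^\vee\in2Y$, and put
$$n_a=(1-\tau_a\tau'_ae^a)(1+\tau_a\tau_a'^{-1}e^a),\quad
c_a=\frac{n_a}{\tau_a(1-e^{2a})},\quad \TT_a=\tau_a+c_a(s_a-1).$$
The double affine Hecke algebra $H\subset K*\WW$ is generated by $\La$, the $\TT_a$ for simple roots $a$, and the elements of length zero. The standard elements $\TT_w$, $w\in\WW$, form a $\La$-basis of $H$, and
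$$\TT_w=\Big(\prod_{a>0,\ w^{-1}a<0}c_a\Big)w+\mbox{terms lower in the Bruhat order}.\eqno(1.1)$$
This gives Condition G1.

As walls we take the zeros of the linear factors of $n_a$ and of $1-e^{2a}$, for all $a\in R$. For a simple root we have $n_as_a\in H$. Multiplying along a reduced word, we get
$$n_ww\in H,\qquad n_w=\prod_{a>0,\ w^{-1}a<0}n_a .\eqno(1.2)$$
For $w=t_\mu$ only roots with $\langle\alpha,\mu\rangle\ne0$ occur. This gives Condition G2.

The algebra $H$ is Noetherian. To see this, filter it by length. In the graded algebra $\TT_v\TT_w$ equals $\TT_{vw}$ if the lengths add, and zero otherwise. The subalgebra $\bigoplus_\mu\La\TT_{t_\mu}$ is generated over $\La$ by finitely many commuting elements normalizing $\La$, so it is Noetherian. For each positive finite root $\alpha$, let $k_\alpha(w)$ be the signed number of root hyperplanes of direction $\alpha$ between the fundamental alcove and its image under $w$. The length of $w$ is $\sum|k_\alpha(w)|$, and $k_\alpha(t_\mu w)=k_\alpha(t_\mu)+k_\alpha(w)$. By Dickson's lemma, every $w$ is a product $t_\mu w'$ in which the lengths add and $w'$ belongs to a finite set. So the graded algebra is a finite left module over the above subalgebra, and by symmetry a finite right module.

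\st{Example 2. Quantized Coulomb branches.}
Let $\bf G$ be a connected reductive group with coweight lattice $Y=P$ and Weyl group $W$, and let $\bf N$ be a representation of $\bf G$. Let $U$ be the quantized Coulomb branch algebra with numerical flavour parameters. We take either the homological version at $\hbar=1$ (additive case) or the $K$-theoretic version (multiplicative case). In the latter case we assume that the derived subgroup of $\bf G$ is simply connected.

We need only the following consequence of the cell decomposition and of localization to fixed points ([BFN], Sections 5 and 6; for $K$-theory see also [FT], Section 8). The algebra $U$ satisfies $\La^W\subset U\subset(K*P)^W$. It is the direct sum, over dominant $\la$, of the $\La^W$-modules of dressed monopole operators
$$M_{\la,f}=\sum_{w\in W/W_\la}w(f\gamma_\la)\,t_{w\la}+\ldots,\qquad f\in\La^{W_\la}.\eqno(1.3)$$
The omitted terms involve $t_\nu$ with $\nu$ conjugate to a dominant coweight smaller than $\la$. The function $\gamma_\la$ is $W_\la$-invariant. Up to a unit, it is a ratio of products of functions $\chi-c$, where $\chi$ is a root or a weight of $\bf N$ with $\langle\chi,\la\rangle\ne0$, and $c$ lies in a fixed finite union of cosets of $q^\Z$.

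We show that $U$ is Morita equivalent to an algebra satisfying G1 and G2. For every $\mu$ the ring $\La$ is projective over $\La^{W_\mu}$, by the theorems of Chevalley and of Pittie and Steinberg [S]. Put
$$D_\mu=\End_{\La^{W_\mu}}(\La)\subset K*W_\mu,$$
and let $e_\mu$ be the symmetrizer of $W_\mu$. Then $D_\mu e_\mu D_\mu=D_\mu$. Write $D=D_0$, $e=e_0$, and define $A=D\,Ue\,D$. This is an algebra containing $D$, with $eAe\cong U$ and $AeA=A$. If $S$ is finite and $W$-biinvariant, then $A[S]=D\,(Ue)[S]\,D$. So (1.3) gives Condition G1.

To check G2, let $\mu\ne0$ be conjugate to $\la$. For $g\in\WW$ and $\chi\in Y^*$, the operation $a\mapsto g(\chi)a-a\chi$ preserves $A$. It deletes the term of $a$ at $g$ and multiplies the term at $g'$ by $g(\chi)-g'(\chi)$. Start with $M_{\la,1}e$ and delete all terms at elements $g=t_\nu w\notin t_\mu W_\mu$, choosing $\chi$ as follows.

If $w\notin W_\mu$, let $\chi$ be the sum of the roots positive on $\mu$. The terms at $t_\mu W_\mu$ are then multiplied by a common factor. Up to a unit, it is the equation of a hypersurface with character $w\chi-\chi$ and constant in $q^\Z$. We have $\langle w\chi-\chi,\mu\rangle<0$, and only finitely many characters $w\chi-\chi$ arise as $\mu$ varies.

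If $w\in W_\mu$ and $\nu\ne\mu$, let $\chi$ be a positive multiple of $(\mu,\cdot)$ for a rational invariant scalar product. Since $|\nu|\le|\mu|$, we have $\langle\chi,\nu\rangle<\langle\chi,\mu\rangle$, and the common factor is a unit.

Now clear denominators and multiply by $W_\mu$-conjugates of the factors. We obtain $ft_\mu e_\mu\in A$, where $f$ is $W_\mu$-invariant and has the form required in G2, for an arrangement independent of $\mu$. The element $t_\mu$ normalizes $D_\mu$, and $f$ commutes with $D_\mu$. Therefore
$$ft_\mu\in ft_\mu D_\mu e_\mu D_\mu=D_\mu\, ft_\mu e_\mu\,D_\mu\subset A .$$

\section{Weight modules detect prime ideals}

In this section we show that every prime ideal is an intersection of annihilators of simple weight modules (Proposition 2.5). Lemmas 2.1 and 2.2 use only Condition G1.

We regard $A$ and its two-sided ideals as modules over $\La\otimes\La=\C[T\times T]$. The summand $Kw$ of $K*\WW$ is supported on the graph $\{(wx,x)\}$. For $x\in T$, let $\nn_x$ be the maximal ideal of $x$ in $\La^{\WW_x}$, and let $O_x$ be the corresponding local ring. For an ideal $I$ we put
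$$\WW_{yx}=\{w\in\WW:wx=y\},\qquad I_{yx}=I[\WW_{yx}]\,O_x\subset K*\WW .$$
Then $A_{zy}A_{yx}\subset A_{zx}$. The algebra $A_{xx}$ is a finite module over its central subring $O_x$, and it contains the local ring of $T$ at $x$.

\st{Lemma 2.1.}
1) The module $I_{yx}$ is the localization of $I$ at the point $(y,x)$. In particular, $I'\subset I$ if and only if $I'_{yx}\subset I_{yx}$ for all $x,y$.\\
2) For any ideals $I,I'$ we have $(II')_{zx}=\sum_yI_{zy}I'_{yx}$.

\st{Proof.} 1) Let $a\in I$. The graphs of the elements $w\notin\WW_{yx}$ that occur in $a$ miss the point $(y,x)$. So there is $\varphi\in\La\otimes\La$ such that
$$\varphi\cdot a\in I[\WW_{yx}],\qquad \varphi\equiv1\mbox{ at $(y,x)$ to any prescribed order}.\eqno(2.1)$$
Thus $I$ and $I[\WW_{yx}]$ have the same localization. The latter module is finite over $\La^{\WW_x}$, and $(y,x)$ is the only possible point of its support over $\nn_x$. So its localization is $I_{yx}$.

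2) The inclusion $\supset$ is clear. Let $a\in I$ and $b\in I'$. The cyclic $\La^{\otimes3}$-module $M=\La a\La\otimes_\La\La b\La$ is finite over the two outer factors. For each of the finitely many points $(z,y,x)$ of its support, choose $a_y\in I[\WW_{zy}]$ and $b_y\in I'[\WW_{yx}]$ as in (2.1). The element $a_y\otimes b_y$ generates $M$ at that point. Hence $\La a\La b\La$ and $\sum_y\La a_y\La b_y\La$ have the same localization at $(z,x)$. $\Box$

\medskip
An $A$-module $M$ is a {\it weight module} if $\La$ acts on it locally finitely. Then $M=\bigoplus_{x\in T}M_x$, where $M_x$ is the generalized eigenspace, and $A_{yx}$ maps $M_x$ to $M_y$. For an ideal $I$ and a vector $m\in M_x$, formula (2.1) gives
$$Im=\bigoplus_yI_{yx}m .\eqno(2.2)$$

\st{Lemma 2.2.} The map $L\mapsto L_x$ is a bijection between isomorphism classes of simple weight modules with $L_x\ne0$ and of simple $A_{xx}$-modules. The space $L_x$ is finite dimensional. An ideal $I$ annihilates such a module $L$ if and only if $I_{xx}L_x=0$.

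\st{Proof.} By (2.2), the $A_{xx}$-module $L_x$ is simple. Any simple $A_{xx}$-module $V$ is killed by $\nn_x$, so it is finite dimensional.

Given $V$, consider the weight module $M=A/A\nn_x$. It is generated by $M_x=A_{xx}/A_{xx}\nn_x$. Write $V=M_x/V'$. By (2.2), the module $M/AV'$ has $x$-component $V$. Its proper submodules are those with zero $x$-component, so it has a unique simple quotient. Every simple weight module with $x$-component $V$ is a quotient of $M/AV'$.

Finally, $IL=IL_x$ is a submodule of $L$ with $x$-component $I_{xx}L_x$. $\Box$

\medskip
From now on $A$ satisfies both G1 and G2. We say that $x$ and $x+\mu$ are {\it linked} if $t_\mu\in A_{x+\mu,x}$ and $t_{-\mu}\in A_{x,x+\mu}$. This is an equivalence relation. For linked points, $t_\mu$ identifies $M_x$ with $M_{x+\mu}$, and conjugation by $t_\mu$ identifies $I_{xx}$ with $I_{x+\mu,x+\mu}$.

By G2, the points are linked whenever $f_\mu(x+\mu)\ne0$ and $f_{-\mu}(x)\ne0$. If $\mu\in P_Z$, then no wall occurring in $f_{\pm\mu}$ contains $Z$. Therefore
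$$x\mbox{ and }x+\mu\mbox{ are linked for all }x\in Z^\circ,\ \mu\in P_Z .\eqno(2.3)$$

\st{Lemma 2.3.} There is a finite set ${\cal Z}$ of flats such that every point of $T$ is linked to a point of $Z^\circ$ for some $Z\in{\cal Z}$. There is an integer $c$ such that every $\WW$-orbit consists of at most $c$ linkage classes.

\st{Proof.} By Lemma 1.3 it suffices to study the translates $Z+\nu$, $\nu\in P$, of one flat $Z$. Let $\Phi$ be the finite set of those characters of walls that are constant on $Z$. Write $\beta\preceq\mu$ if, for each $\chi\in\Phi$, the number $\langle\chi,\beta\rangle$ lies between $0$ and $\langle\chi,\mu\rangle$.

By Dickson's lemma, the image of $P$ in $\Z^\Phi$ has finitely many minimal nonzero elements. Lift them to $P$, and add generators of the kernel together with their negatives. We get a finite set $B$ such that every $\mu\in P$ is a sum of elements $\beta\in B$ with $\beta\preceq\mu$.

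A wall with character $\chi$ can meet $Z^\circ+\nu$ only if $\chi\in\Phi$, and only for one value of $\langle\chi,\nu\rangle$. Let $N$ bound the absolute values of these numbers for all walls occurring in $f_{\pm\beta}$, $\beta\in B$. Say that $\nu$ and $\nu'$ have the same type if, for each $\chi\in\Phi$, the numbers $\langle\chi,\nu\rangle$ and $\langle\chi,\nu'\rangle$ are equal, or both greater than $N$, or both less than $-N$. There are finitely many types.

Let $\nu$ and $\nu'$ have the same type. Pass from $\nu$ to $\nu'$ by steps $\beta\in B$ with $\beta\preceq\nu'-\nu$. If a character $\chi\in\Phi$ occurs in $f_{\pm\beta}$, then $\langle\chi,\beta\rangle\ne0$. Hence $\langle\chi,\nu\rangle\ne\langle\chi,\nu'\rangle$, and $|\langle\chi,\cdot\rangle|>N$ along the whole path. So every step is a link, and $x+\nu$ is linked to $x+\nu'$ for all $x\in Z^\circ$. Both statements follow. $\Box$

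\st{Lemma 2.4.} Let $I,I'$ be ideals. Suppose that $(I'_{xx})^n\subset I_{xx}$ for all $x$ in a $\WW$-orbit. Then $(I'^{\,cn})_{yx}\subset I_{yx}$ for all $x,y$ in this orbit.

\st{Proof.} By Lemma 2.1, the left side is a sum of products $I'_{x_0x_1}\cdots I'_{x_{cn-1}x_{cn}}$. Some linkage class occurs at least $n+1$ times among the $x_i$. Identify these occurrences by translations. The segments between them give $n$ consecutive factors from one ideal $I'_{zz}$, so the product lies in $I_{yx}$. $\Box$

\st{Proposition 2.5.} Let $I$ be an ideal, and let $I'$ be the intersection of the annihilators of the simple weight $A/I$-modules. Then a power of $I'$ lies in $I$. In particular, $I'=I$ if $I$ is prime.

\st{Proof.} Let $G\subset\WW$ be a finite subgroup and $B=A[G]$. The algebra $B$ is a finite module over its central subalgebra $\La^G$. So the simple modules of $B/I[G]$ are finite dimensional, and its Jacobson radical is nilpotent. We claim that $I'[G]$ annihilates every simple $B/I[G]$-module $V$.

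Let $x$ be a weight of $V$. The algebra $B$ itself satisfies G1, and exactness of localization gives an embedding of finite $O_x$-algebras
$$B_{xx}/I[G]_{xx}\subset A_{xx}/I_{xx}.$$
By Lemma 2.2, the image of $I'_{xx}$ lies in the radical of the larger algebra. If an element $b$ of the smaller algebra is invertible in the larger one, then $b^{-1}$ is integral over $O_x$, and hence is a polynomial in $b$. Therefore the image of $I'[G]_{xx}$ lies in the radical of the smaller algebra. It kills the simple module $V_x$, and the claim follows from Lemma 2.2 applied to $B$.

Since ${\cal Z}$ is finite, there is $n$ such that $I'[G_Z]^n\subset I$ for all $Z\in{\cal Z}$. Then $(I'_{xx})^n\subset I_{xx}$ for $x\in Z^\circ$, $Z\in{\cal Z}$. By Lemma 2.3 the same holds for all $x\in T$. Lemmas 2.4 and 2.1 give $I'^{\,cn}\subset I$. $\Box$

\section{Description of spectrum}

We first prove finiteness of the spectrum (Theorem 3.1). Then we study rings of fractions of prime factors (Theorem 3.4) and classify the prime ideals of $H$ (Theorem 3.7).

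\st{Theorem 3.1.} Let $A$ satisfy Conditions G1 and G2. Then\\
1) $A$ has finitely many prime ideals;\\
2) every prime ideal of $A$ is the annihilator of a simple weight module.

\st{Proof.} For a flat $Z$, let $\nn_Z\subset\La^{G_Z}$ be the ideal of functions vanishing on $Z$. Let $\Sigma_Z$ be the set of prime ideals $Q$ of $A[G_Z]$ with $Q\cap\La^{G_Z}=\nn_Z$. This set is finite, since $A[G_Z]$ is a finite $\La^{G_Z}$-module. We shall show that a prime ideal $\pp$ of $A$ is determined by a pair $Z\in{\cal Z}$, $Q\in\Sigma_Z$.

Let ${\cal L}$ be the set of simple weight $A/\pp$-modules, up to isomorphism. Fix $Z\in{\cal Z}$ and consider the maximal ideals
$$\Ann_{A[G_Z]}L_x,\qquad L\in{\cal L},\quad x\in Z^\circ,\quad L_x\ne0 .\eqno(3.1)$$
Let $Q_1,\ldots,Q_r$ be the minimal primes over their intersection. Each $Q_i$ contains $\nn_Z$ and is the intersection of those ideals (3.1) that contain it. If $Q_i\notin\Sigma_Z$, then the corresponding points $x$ lie in a proper closed subset of $Z$.

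Suppose that $L\in{\cal L}$ has a weight $x\in Z^\circ$. By (2.3) all points of $x+P_Z$ are weights of $L$, and by Lemma 1.3 they are dense in $Z$. One of them avoids the above closed subsets. So some $Q_i\in\Sigma_Z$ kills a nonzero space $L_y$ with $y\in Z^\circ$. Denote by ${\cal L}(Z,Q_i)$ the set of all $L\in{\cal L}$ with this property.

By Lemma 2.3, the finitely many sets ${\cal L}(Z,Q_i)$ with $Z\in{\cal Z}$ and $Q_i\in\Sigma_Z$ cover ${\cal L}$. By Proposition 2.5, $\pp=\bigcap_{L\in{\cal L}}\Ann L$. Since $\pp$ is prime, it equals the intersection taken over just one of these sets, say ${\cal L}(Z,Q)$. Lemma 2.2 now shows that, for every ideal $I$ of $A$,
$$I\subset\pp\iff I[G_Z]\subset Q .$$
Thus $(Z,Q)$ determines $\pp$, which proves 1).

The ideals $\Ann L$ are prime, so by 1) there are finitely many of them. Hence $\pp$ is a finite intersection of such ideals and equals one of them. $\Box$

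\medskip
Recall that a prime ideal $\pp$ is {\it rational} if the extended centroid of $A/\pp$ is $\C$. The Dixmier--Moeglin equivalence says that primitive, rational and locally closed prime ideals coincide.

\st{Corollary 3.2.} The algebras $H$ and $U$ of Examples 1 and 2 have finitely many prime ideals. Each of them is the annihilator of a simple module that is locally finite over $\La$, respectively over $\La^W$. Both algebras satisfy the Dixmier--Moeglin equivalence.

\st{Proof.} Apply Theorem 3.1, and for $U$ use the Morita equivalence $L\mapsto eL$. Every point of a finite spectrum is locally closed. The extended centroid of $A/\Ann L$ embeds in $\End_AL$, and $\End_AL=\C$ because the weight spaces of $L$ are finite dimensional. So all prime ideals have all three properties. $\Box$

\medskip
For an ideal $\pp$, let $\Supp\pp\subset T$ be the zero set of $\pp\cap\La$. Equivalently, $x\in\Supp\pp$ if and only if $1\notin\pp_{xx}$.

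\st{Lemma 3.3.} Suppose that $A$ is Noetherian. Let $\pp$ be a prime ideal and $d=\dim\Supp\pp$. Then\\
1) every nonzero finitely generated $\La$-subbimodule of $A/\pp$ has support of dimension $d$;\\
2) the irreducible components of $\Supp\pp$ are flats of dimension $d$;\\
3) $\pp=\Ann L$ for a simple weight module $L$ having a weight in $Z^\circ$, where $Z$ is one of these components.

\st{Proof.} 1) A bimodule $\La a\La$ is supported on finitely many graphs. So it has the same dimension as a left module, as a right module and as a bimodule. This dimension is at most $d$ for $a\in A/\pp$. The elements for which it is less than $d$ form a two-sided ideal $N$. Since $N$ is finitely generated as a right ideal, it is killed on the left by an ideal of $\La$ whose zero set has dimension less than $d$. That ideal is not contained in $\pp$. As $\pp$ is prime, $N=0$.

2) Applying 1) to $\La/(\pp\cap\La)$, we see that all components have dimension $d$. The set $\Supp\pp$ is stable under linkage. By (2.3) and Lemma 1.3, it contains $Z(x)$ whenever it contains $x$. There are countably many flats and $\C$ is uncountable, so every component is a flat.

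3) Let $I$ be the intersection of the annihilators of the simple weight $A/\pp$-modules that have a weight in $Z^\circ$ for some component $Z$. By Theorem 3.1 it is enough to show that $I=\pp$.

Fix a component $Z$, and put $G=G_Z$ and $B=A[G]/\pp[G]$. By 1), all associated primes of the $\La^G$-module $B$ have dimension $d$. A point $x\in Z^\circ$ lies on no other component of $\Supp\pp$. Hence $A_{xx}/\pp_{xx}$ embeds in the Artinian algebra $B_{\nn_Z}$.

Since $Z^\circ$ is dense, every prime of $B$ over $\nn_Z$ is an intersection of maximal ideals over points of $Z^\circ$. By Lemma 2.2 it contains the image of $I[G]$. So this image is nilpotent in $B_{\nn_Z}$. We conclude that there is $n$ with $(I_{xx})^n\subset\pp_{xx}$ whenever $\dim Z(x)=d$; outside $\Supp\pp$ this inclusion is trivial.

By Lemma 2.4, the bimodule $(I^{cn}+\pp)/\pp$ vanishes at all points $(y,x)$ with $\dim Z(x)=d$. If it were nonzero, then by 1) the second projection of its support would contain a component of $\Supp\pp$. This is impossible. Thus $I^{cn}\subset\pp$, and $I=\pp$. $\Box$

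\st{Theorem 3.4.} Let $A$, $\pp$ and $d$ be as in Lemma 3.3. Then $\Fract(A/\pp)$ is Morita equivalent to an algebra that is finite dimensional, on both sides, over a skew subfield ${\cal D}$. In the multiplicative case ${\cal D}$ is the skew field of fractions of the twisted Laurent polynomial algebra with relations
$$y_iy_j=y_jy_i,\qquad\theta_i\theta_j=\theta_j\theta_i,\qquad y_i\theta_j=q^{m\delta_{ij}}\theta_jy_i\qquad(1\le i,j\le d),$$
for some integer $m>0$. In the additive case ${\cal D}$ is the $d$-th Weyl skew field.

\st{Proof.} Put $\bar A=A/\pp$ and $\bar\La=\La/(\pp\cap\La)$. Let $S\subset\bar\La$ consist of the functions that vanish identically on no component of $\Supp\pp$. By Lemma 3.3 they are regular in $\bar A$. For $a\in\bar A$, the module $S^{-1}(\La a\La)$ has finite length over $S^{-1}\bar\La$. Right multiplication by an element of $S$ is injective on it, hence bijective. With the symmetric statement, this shows that $S$ is a denominator set.

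Choose a component $Z$. Let $\epsilon\in S^{-1}\bar\La$ be the corresponding idempotent, and put $B=\epsilon(S^{-1}\bar A)\epsilon$. As a $\La\otimes\La$-module, $B=\bigoplus_gB_g$. Here $g$ runs over the maps $Z\to Z$ induced by elements $w\in\WW$, and $B_g$ is the localization of $\bar A$ at the generic point of the graph of $g$. As in Lemma 2.1, $B_g$ is a localization of the image of $A[wG_Z]$. So it has finite length over $\epsilon S^{-1}\bar\La$ on both sides.

For $\mu\in P_Z$ we have $\epsilon u_\mu=u_\mu\epsilon$, and $f_\mu\epsilon$ is invertible in $B$. The elements $\theta_\mu=(f_\mu\epsilon)^{-1}u_\mu\epsilon$ satisfy
$$\theta_\mu\theta_\nu=\theta_{\mu+\nu},\qquad\theta_\mu f=t_\mu(f)\theta_\mu,\qquad\theta_\mu B_g=B_{t_\mu g}.$$
Choose $y_i\in Y^*$ and $\mu_j\in P_Z$ with $\langle y_i,\mu_j\rangle=m\delta_{ij}$ for $1\le i,j\le d$, and put $\theta_j=\theta_{\mu_j}$. The field $F=\C(y_1,\ldots,y_d)$ embeds in $\epsilon S^{-1}\bar\La$, and every $B_g$ is finite dimensional over it. The translations by the $\mu_j$ generate a subgroup of finite index in the group of all $g$. Hence $B$ is free of finite rank, on both sides, over the Ore domain $B_0=F[\theta_1^{\pm1},\ldots,\theta_d^{\pm1}]$.

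The argument of the first paragraph shows that $B_0\setminus\{0\}$ is a denominator set in $B$. The localization is finite dimensional over ${\cal D}=\Fract(B_0)$. Being Artinian, it coincides with $\Fract(B)=\epsilon\Fract(\bar A)\epsilon$. $\Box$

\medskip
We now turn to the double affine Hecke algebra $H$.

\st{Notation 3.5.} Let $J$ be a subset of the finite simple roots. Let $R_J$ be the set of affine roots with gradient in $\Q J$, and put
$$R_J^+=R_J\cap R^+,\qquad\WW_J=W_J\ltimes(P\cap\Q J^\vee).$$
Let $H_J\subset K*\WW_J$ be the double affine Hecke algebra of $R_J$ with the same parameters. It is generated by $\La$, the $\TT_b$ for simple roots $b$ of $R_J^+$, and the elements of $\WW_J$ preserving $R_J^+$. It has a basis $\TT_w^J$, $w\in\WW_J$, as in (1.1), so it satisfies G1.

Let $T_J\subset T$ be the identity component of the common kernel of the roots in $J$. Translation by $z\in T_J$ is an automorphism of $H_J$. The corresponding {\it twist} of a module $V$, with weights shifted by $z$, is denoted by $V^z$.

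An element $g\in\WW$ is {\it $J$-reduced} if $gR_J^+\subset R^+$. Every coset $g\WW_J$ contains such an element. A point $x\in T$ is {\it $J$-general} if $\WW_x\subset\WW_J$ and $x$ lies on no wall attached to a root outside $R_J$.

\medskip
If an element $t_\nu w$ fixes a coset of $T_J$ pointwise, then $w\in W_J$, and $\nu$ is killed by all $W_J$-invariant characters. So $t_\nu w\in\WW_J$. It follows that every coset of $T_J$ contains $J$-general points. It also follows that, if such a coset is a flat $Z$, then all points of $Z^\circ$ are $J$-general. Conversely, $Z(x)\supset x+T_J$ for every $J$-general $x$. Finally, every flat is $W$-conjugate to a coset of some $T_J$, because the fixed space of an element of $W$ is an intersection of root hyperplanes.

\st{Lemma 3.6.} Let $x$ be $J$-general.\\
1) If $g$ is $J$-reduced, then $g\in H_{gx,x}$ and $g^{-1}\in H_{x,gx}$.\\
2) $H_{yx}=(H_J)_{yx}$ for all $y\in\WW_Jx$.\\
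3) If $L$ is a simple weight $H$-module with $L_x\ne0$, then $\bigoplus_{y\in\WW_Jx}L_y$ is a simple $H_J$-module.

\st{Proof.} Let $S\subset\La$ be the multiplicative set generated by the units and the equations of the walls attached to roots outside $R_J$. It is $\WW_J$-stable, and its elements vanish nowhere on $\WW_Jx$. For a $J$-reduced $g$, formula (1.2) gives
$$n_{g^{-1}}\,g^{-1}\in H,\qquad g\cdot g^{-1}(n_g)\in H,\qquad n_{g^{-1}},\ g^{-1}(n_g)\in S .\eqno(3.2)$$
This proves 1).

Let $B$ be an algebra with $\La\subset B\subset K*\WW_J$, and let $b\in B$, $f\in S$. Right multiplication by $f$ on $\La b\La$ satisfies the polynomial $\prod_w(X-w(f))$, where $w$ runs over the elements occurring in $b$. Its constant term lies in $S$. With the symmetric statement, this shows that $S^{-1}B=BS^{-1}$ is an algebra. We claim that
$$S^{-1}H[\WW_J]=S^{-1}H_J .\eqno(3.3)$$

Let $b$ be a simple root of $R_J^+$. Inside the fundamental alcove of $R_J$ there is an alcove of $R$ with a facet on the hyperplane $b=0$. So there is a $J$-reduced $g$ such that $gb$ is simple in $R$. By (3.2), the element $\TT_b=g^{-1}\TT_{gb}\,g$ lies in the left side of (3.3). The same is true, again by (3.2), for the elements of $\WW_J$ preserving $R_J^+$. This proves the inclusion $\supset$.

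Conversely, let $h\in S^{-1}H[\WW_J]$, and let $w$ be an element of maximal length occurring in $h$. The functions $c_a$ with $a\notin R_J$ are units of $S^{-1}\La$. So, by (1.1), the coefficient of $w$ in $h$ is an $S^{-1}\La$-multiple of its coefficient in $\TT^J_w$. The other elements occurring in $\TT_w^J$ are lower than $w$ in the Bruhat order of $\WW_J$, and therefore shorter in $\WW$. Subtracting and using induction, we get (3.3).

Localizing (3.3) at $(y,x)$ gives 2). The sum in 3) is a module over the algebra (3.3). It is simple over $H_J$ by 2) and (2.2). $\Box$

\medskip
A {\it cuspidal pair} $(J,V)$ consists of a subset $J$ and a finite dimensional simple $H_J$-module $V$. If $gR_J^+=R_{J'}^+$ for some $g\in\WW$, then $gH_Jg^{-1}=H_{J'}$, and $V$ defines an $H_{J'}$-module $gV$. Two pairs $(J,V)$ and $(J',V')$ are {\it equivalent} if $V'$ is isomorphic to a twist of such a module $gV$.

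The weights of $V$ lie in one $\WW_J$-orbit, so after a twist they are all $J$-general. Then, by Lemmas 2.2 and 3.6, there is a unique simple weight $H$-module $L(J,V)$ whose part over this orbit is $V$.

\st{Theorem 3.7.} Let $q$ not be a root of unity. The map
$$(J,V)\mapsto\Ann L(J,V)$$
is a bijection from the set of equivalence classes of cuspidal pairs onto the set of prime ideals of $H$. The support of this ideal has dimension $\dim T-|J|$.

\st{Proof.} We proceed in four steps.

\st{Step 1.} We compute the support. Put $L=L(J,V)$, and let $P^J\subset P$ be the sublattice orthogonal to $J$. Its elements fix $R_J$ pointwise, and $P^J\WW_J$ has finite index in $\WW$. So the cosets in $\WW/\WW_J$ have $J$-reduced representatives $g_it_\mu$, with $\mu\in P^J$ and finitely many $g_i$. By Lemma 3.6 the nonzero weight spaces of $L$ are
$$L_{g_i(y+\mu)}=g_it_\mu V_y,\qquad \mu\in P^J,\quad y\mbox{ a weight of }V.\eqno(3.4)$$
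Their dimensions are bounded. Hence $\Supp\Ann L$ is the closure of the set of weights, that is, the finite union of the cosets $g_i(y+T_J)$. These cosets are flats by Lemma 3.3. Since $y+\mu$ is $J$-general, each weight lies on exactly one of them.

\st{Step 2.} The map is well defined. If $gR_J^+=R_{J'}^+$, then $L(J',gV)=L(J,V)$ by Lemma 3.6. It remains to consider twists.

Let $x$ be a weight of $V$, and put $Z=x+T_J$ and $G=\WW_x$. The twists of $V_x$ form a homomorphism
$$\rho:H_J[G]\to\End(V_x)\otimes\C[Z],\eqno(3.5)$$
whose value at $x+z$ is the action on $(V^z)_{x+z}$. The group $G$ fixes $Z$ pointwise, so $\rho(\La^G)=\C[Z]$. Each fibre of $\rho$ is a simple module. Therefore $\rho$ is surjective.

Let $I=\Ann L$ and $h\in I[G]$. By (3.3), $fh\in H_J[G]$ for some $f\in S$. By (3.4), $\rho(fh)$ vanishes on the dense set $x+P^J$, so it is zero. Thus $I[G]$ kills $(V^z)_{x+z}$ whenever $x+z$ is $J$-general. By Lemma 2.2, $I\subset\Ann L(J,V^z)$. Equality follows by symmetry.

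\st{Step 3.} The map is surjective. Let $\pp$ be prime, and choose $L$ as in Lemma 3.3, 3). Some weight of $L$ lies in $Z^\circ$ for a component $Z$ of $\Supp\pp$. We can write this weight as $gx$, where $g$ is $J$-reduced and $Z(x)=x+T_J$. Then $x$ is $J$-general. By Lemma 3.6, $L_x\ne0$, and $V=\bigoplus_{y\in\WW_Jx}L_y$ is a simple $H_J$-module.

For every weight $y$ of $V$, the flat $y+T_J$ is a component of $\Supp\pp$. So only finitely many such cosets occur. The $W_J$-invariant characters are constant on $\WW_Jx$, and they cut out a finite subset of each coset. Hence $V$ is finite dimensional, and $L=L(J,V)$.

\st{Step 4.} The map is injective. Suppose that $L=L(J,V)$ and $L(J',V')$ have the same annihilator $\pp$. Let $x'$ be a weight of $V'$, and put $Z=x'+T_{J'}$ and $G=\WW_{x'}$. By Step 1, $Z$ is the only component of $\Supp\pp$ through $x'$.

The weights of $L$ on $Z$ come from the finitely many pairs $(i,y)$ in (3.4) with $g_i(y+T_J)=Z$. For such a pair $g_iR_J=R_{J'}$, and so $g_iR_J^+=R_{J'}^+$. Let $\rho_1,\ldots,\rho_k$ be the homomorphisms (3.5) of $H_{J'}[G]$ attached to the modules $g_iV$ and their weights $g_iy$. The ideal $N=\bigcap_j\ker\rho_j$ kills $L_p$ for all $p\in Z$.

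Choose $f_1,f_2\in\La^G$, nonzero at $x'$, such that $f_1$ kills $L_p$ for all $p\notin Z$, and $f_2H_{J'}[G]\subset H$. The first choice is possible by Step 1, and the second by Lemma 3.6. Then $f_1f_2N\subset\pp$. Hence $N$ kills the simple module $V'_{x'}$, and so does some $\ker\rho_j$. Since $\rho_j$ is surjective, $V'_{x'}$ is its fibre at $x'$. By Lemma 2.2, applied to $H_{J'}$, the module $V'$ is a twist of the corresponding $g_iV$. $\Box$

\st{Corollary 3.8.} The algebra $H$ is simple if and only if no $H_J$ with $J\ne\emptyset$ has a nonzero finite dimensional module.

\st{Proof.} We have $H_\emptyset=\La$ and $T_\emptyset=T$, so the pairs with $J=\emptyset$ form one class. The corresponding prime ideal has support $T$, so it meets $\La$ in zero. A nonzero ideal contains a nonzero element of some $Kw$, by the argument used for (2.1). By (1.2) it then contains a nonzero element of $\La$. Hence this prime ideal is zero, and $H$ is simple exactly when there are no other prime ideals. $\Box$

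\st{Example 3.9.} The requirement $\langle\chi,\mu\rangle\ne0$ in Condition G2 cannot be dropped. Let $T=(\C^*)^2$ with coordinates $y_1,y_2$, let $P=\Z^2$ and $W=1$, and put
$$A=\La+(y_1-1)(\La*P).$$
This algebra satisfies G1 and contains $(y_1-1)t_\mu$ for all $\mu$. But it maps onto $\C[y_2^{\pm1}]$, so its spectrum is infinite. The assumption on $q$ is necessary as well. If $q$ is a root of unity and all $\tau_a=\tau_a'=1$, then the double affine Hecke algebra is the skew group ring $\La*\WW$. It is a finite module over a centre of dimension $2\dim T$.

\begin{thebibliography}{DFO}
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, Towards a mathematical definition of Coulomb branches of 3-dimensional ${\cal N}=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[C]{C} I.~Cherednik, Double affine Hecke algebras, London Math. Soc. Lecture Note Series 319, 2005.
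\bibitem[D]{D} M.~Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, Ann. of Math. 105 (1977).
\bibitem[DFO]{DFO} Yu.~Drozd, V.~Futorny, S.~Ovsienko, Harish-Chandra subalgebras and Gelfand--Zetlin modules, in: Finite-dimensional algebras and related topics, Kluwer, 1994.
\bibitem[FO]{FO} V.~Futorny, S.~Ovsienko, Galois orders in skew monoid rings, J. Algebra 324 (2010); Fibers of characters in Gelfand--Tsetlin categories, Trans. Amer. Math. Soc. 366 (2014).
\bibitem[FT]{FT} M.~Finkelberg, A.~Tsymbaliuk, Multiplicative slices, relativistic Toda and shifted quantum affine algebras, Progr. Math. 330, 2019.
\bibitem[G]{G} V.~Ginzburg, On primitive ideals, Selecta Math. 9 (2003).
\bibitem[L1]{L1} I.~Losev, Completions of symplectic reflection algebras, Selecta Math. 18 (2012).
\bibitem[L2]{L2} I.~Losev, Bernstein inequality and holonomic modules, Adv. Math. 308 (2017).
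\bibitem[Lu]{Lu} G.~Lusztig, Affine Hecke algebras and their graded version, J. Amer. Math. Soc. 2 (1989).
\bibitem[M]{M} I.~G.~Macdonald, Affine Hecke algebras and orthogonal polynomials, Cambridge Tracts in Math. 157, 2003.
\bibitem[MV]{MV} I.~Musson, M.~Van den Bergh, Invariants under tori of rings of differential operators and related topics, Mem. Amer. Math. Soc. 136 (1998).
\bibitem[P]{P} A.~N.~Panov, Stratification of prime spectrum of quantum solvable algebras, Comm. Algebra 29 (2001).
\bibitem[S]{S} R.~Steinberg, On a theorem of Pittie, Topology 14 (1975).
\bibitem[V]{V} E.~Vasserot, Induced and simple modules of double affine Hecke algebras, Duke Math. J. 126 (2005).
\bibitem[W]{W} B.~Webster, Gelfand--Tsetlin modules in the Coulomb context, arXiv:1904.05415.
\end{thebibliography}
\end{document}
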